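\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{introA}{Theorem \ref{thm:formula}}
\newtheorem*{introB}{Theorem \ref{thm:ellipsoid}}
\newtheorem*{introC}{Theorem \ref{thm:rigid}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{note}[thm]{Note}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ind}{\operatorname{ind}}
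\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\title[Embedding obstructions from Morava $K$-theory]{Symplectic embedding obstructions from Morava $K$-theory: the convex toric case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define a sequence of symplectic capacities for each odd prime and each chromatic height, and compute it for all convex toric domains. The computation locates the circle-equivariant Morava $K$-theory of an action sublevel set inside its Tate cohomology. As an application, we solve the stabilized embedding problem between four-dimensional convex toric domains when the source is symmetric: $X\times\bC^N$ embeds into $X'\times \bC^N$ if and only if $X\subset X'$. The same holds for the corresponding $U(d)\times U(d)$-invariant domains in $\bC^{2d}$. We also show that a symmetric convex toric domain in $\bC^3$ embeds into an ellipsoid with two equal axes only if it is contained in it, and prove versions of this in every dimension. These obstructions are torsion phenomena, and the Gutt--Hutchings capacities do not in general detect them.
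\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Let $\mu:\bC^n\to\bR^n_{\ge0}$ be the moment map $\mu_i(z)=\pi|z_i|^2$. By a \emph{moment region} we mean a compact convex set $\Omega\subset\bR^n_{\geq 0}$ which contains a neighborhood of $0$ in the orthant and is downward closed, meaning that $0\le y'\le y\in\Omega$ implies $y'\in \Omega$. Write $\Omega^\circ$ for its interior relative to the orthant. The open set $X_\Omega=\mu^{-1}(\Omega^\circ)$ is a \emph{convex toric domain}. Examples are polydisks and the ellipsoids $E(a_1,\dots,a_n)=\{\sum\mu_i/a_i<1\}$. We call $\Omega$ \emph{symmetric} if it is invariant under permutations of the coordinates.

It is a basic open problem to decide when one such domain embeds symplectically into another. In dimension four the answer is known when the source is an ellipsoid, or more generally concave \cite{McD,CG}. For convex sources ECH capacities are not sharp, although a refinement due to Hutchings settles many cases \cite{Hut}.

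Much less is known in higher dimensions, where Guth discovered unexpected embeddings \cite{Guth}. Attention has focused on the \emph{stabilized problem}, which asks when $X_\Omega\times\bC^N$ embeds into $X_{\Omega'}\times\bC^N$ \cite{HK,Sie,MS1}. McDuff and Siegel solved it for embeddings of a four-dimensional ellipsoid into a ball \cite{MS2}. The capacities of Gutt and Hutchings \cite{GH} are available in all dimensions, and give sharp results for sources such as balls and cubes; see also \cite{RS}. However, they only depend on a small part of the boundary of a symmetric domain \cite{KL}.

The Gutt--Hutchings capacities come from \emph{rational} circle-equivariant homology. In a different context, C\^ot\'e and Kartal \cite{CK} showed how to retain the torsion that rational equivariant localization discards. They use Morava $K$-theory as coefficients, and localize at each finite stage of the action filtration. Their purpose is to recover the homology of a Liouville manifold from its Floer homotopy type. In this paper we apply their idea to embedding problems. For symmetric four-dimensional sources, the torsion turns out to give a complete set of obstructions.

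\subsection{A lattice in Tate cohomology}
Let $K$ be the Morava $K$-theory of height $m$ at an odd prime $p$, so that $K^*(BS^1)=K^*[[u]]$. The observation we take from \cite{CK} is that the Euler class of the character of weight $k\neq0$ is a unit times $u^{\nu(k)}$, where
\begin{equation}\label{eq:nu}
\nu(k)=p^{\,m\cdot\operatorname{ord}_p(k)}.
\end{equation}
Thus inverting $u$ kills every nonconstant orbit, even though $p=0$ in $K^*$. The resulting Tate cohomology of an action sublevel set only sees the constant loops.

For a convex domain, this Tate cohomology has rank one and carries no information by itself. But the equivariant cohomology of the sublevel set maps to a \emph{lattice} in it, and the lattice moves with the action level. Rationally, its position counts orbits, and one recovers the Ekeland--Hofer capacities \cite{EH2}. In Morava $K$-theory a $k$-fold cover is counted with weight $\nu(k)$. The lattice therefore compares the filtration at a given level with the filtration on the $p$-fold covers below that level.

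\subsection{Summary of results}
We define capacities $c^{p,m}_j$, $j\ge1$, for bounded subsets of $\bC^n$. Let $\bN=\{0,1,2,\dots\}$. For $v\in\bN^n$ and $x\in\bR^n_{\ge0}$, put
\[
|v|=\sum_i v_i,\qquad \nu(v)=\sum_{i=1}^n\sum_{k=1}^{v_i}\nu(k),\qquad h_\Omega(x)=\max_{y\in\Omega}\langle x,y\rangle .
\]
Our main computation is the following.

\begin{introA}
For every moment region $\Omega\subset\bR^n_{\ge0}$,
\[
c_j^{p,m}(X_\Omega)=\min\{h_\Omega(v): v\in\bN^n,\ \nu(v)\ge j\}.
\]
\end{introA}

Replacing $\nu(v)$ by $|v|$ gives the formula of Gutt and Hutchings \cite[Thm.\ 1.6]{GH}. We outline the proof in Section \ref{subsec:strategy}.

For $d\geq1$, consider the domain
\[
X^d_\Omega=\{(w_1,\dots,w_n)\in(\bC^d)^n:(\pi|w_1|^2,\dots,\pi|w_n|^2)\in\Omega^\circ\},
\]
so that $X^1_\Omega=X_\Omega$. Define $E^d(a_1,\dots,a_n)$ in the same way. Letting $p\to\infty$ in Theorem \ref{thm:formula}, we obtain:

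\begin{introC}
Let $\Omega,\Omega'\subset\bR^2_{\ge0}$ be moment regions, with $\Omega$ symmetric, and let $d\geq1$, $N\ge0$. Then $X^d_\Omega\times\bC^N$ embeds symplectically into $X^d_{\Omega'}\times\bC^N$ if and only if $\Omega\subset\Omega'$.
\end{introC}

Thus in every dimension $2n\geq4$ there is an infinite-dimensional family of convex domains between which no embedding does better than the inclusion. Some hypothesis on $\Omega$ is needed, since long polydisks can be folded \cite{Sch}. For $d=1$ and $N=0$ we expect that the theorem can also be extracted from Hutchings' criterion \cite{Hut}, and we make no claim to that case. The criterion is specific to dimension four. To our knowledge the theorem is new in all higher dimensions.

Theorem \ref{thm:rigid} is deduced from a statement about any number of factors.

\begin{introB}
Let $\Omega\subset\bR^n_{\ge0}$ be a symmetric moment region, and let $d\ge1$, $N\ge0$. Let $E=E^d(a,\dots,a,b,\dots,b)$, where $a\le b$ and $b$ occurs $\ell$ times, $1\le\ell<n$. Assume that $\ell\le2$, or that $1-1/\ell\le q(1-a/b)\le1$ for some integer $q\geq1$. Then $X^d_\Omega\times\bC^N$ embeds symplectically into $E\times\bC^N$ if and only if $X^d_\Omega\subset E$.
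\end{introB}

For $n=3$ this covers every ellipsoid with two equal axes. We also compute symplectic Banach--Mazur distances (Corollary \ref{cor:BM}) and treat some sources which are not symmetric (Proposition \ref{prop:balanced}). Example \ref{ex:three} exhibits a sharp obstruction which comes from the prime $3$ and is missed by all Gutt--Hutchings capacities.

We do not solve the embedding problem for arbitrary convex toric domains. In particular, we leave open the following question.

\begin{question}
Does Theorem \ref{thm:ellipsoid} hold for all ellipsoids when $n\ge3$?
\end{question}

\begin{rk}[Other sources of ideas]
We use no Floer theory. The variational framework is that of Ekeland and Hofer \cite{EH1,EH2}, in a Galerkin form. The index of Section \ref{sec:index} is an instance of the ideal-valued index of Fadell and Husseini \cite{FH}, which goes back to \cite{FR}. The use of generalized Euler classes in Borsuk--Ulam theorems is classical; see \cite{Bar}. Cyclic symmetries of prime order were used by Chiu \cite{Chiu} for contact non-squeezing. Zhang \cite{Zha} studied the corresponding invariants of convex toric domains, through a lattice point model related to that of Section \ref{sec:sublevel}.
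\end{rk}

\section{Equivariant spaces and the Tate index}\label{sec:index}

\subsection{Reminders in homotopy theory}

\subsubsection{Conventions}
A \emph{representation} is a finite-dimensional unitary representation of $S^1$, and $\bC(k)$ is the character of weight $k$. We write $Y^+$ for the one-point compactification of $Y$, based at infinity, and put $S^W=W^+$. Let $\Sp^{BS^1}$ be the symmetric monoidal $\infty$-category of spectra with an $S^1$-action. For a pointed $S^1$-space $Y$, the reduced Borel cohomology $\widetilde K^q_{S^1}(Y)$ is the group of homotopy classes of maps $\Sigma^\infty Y\to\Sigma^qK$ in $\Sp^{BS^1}$, where $K$ has the trivial action.

\subsubsection{Euler classes}
Fix an odd prime $p$ and $m\ge1$. The Morava $K$-theory $K=K(m)$ is a complex oriented, homotopy commutative ring spectrum. Its coefficient ring is $K^*=\mathbb F_p[v_m^{\pm1}]$, and its $p$-series is $[p](u)=v_mu^{p^m}$ \cite{Wur}. Put $\Lambda=K^*(BS^1)=K^*[[u]]$, with $u$ of cohomological degree $2$. Every nonzero homogeneous element of $\Lambda$ is a unit times a power of $u$.

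If $p\nmid k$, then $[k](u)=ku+\cdots$ is a unit times $u$. Composing with the $p$-series shows that $[k](u)$ is a unit times $u^{\nu(k)}$ for all $k\ne0$; compare \cite[\S2.3]{CK}.

For a representation $W$, the module $\widetilde K^*_{S^1}(S^W)$ is free of rank one over $\Lambda$ on the Thom class $\theta_W$. The restriction of $\theta_W$ to $S^0$ is the Euler class $e(W)$. If $W=\bigoplus\bC(k_j)$ has no nonzero fixed vector, then $e(W)=\prod[k_j](u)$ is a unit times $u^{\nu(W)}$, where $\nu(W)=\sum\nu(k_j)$. For $v\in\bN^n$, let
\[
V_v=\bigoplus_{i=1}^n\bigoplus_{k=1}^{v_i}\bC(k).
\]
Then $\nu(V_v)=\nu(v)$. If $v_i<p^2$ for all $i$, then
\begin{equation}\label{eq:twoscale}
\nu(v)=|v|+(p^m-1)\,\delta(v),\qquad\text{where }\ \delta(v)=\sum_i\lfloor v_i/p\rfloor .
\end{equation}

\subsection{The Tate index}

\subsubsection{The definition}
Fix a representation $F$.

\begin{defn}
Let $Y$ be a pointed $S^1$-space with a pointed equivariant map $S^F\to Y$. The image of $\widetilde K^*_{S^1}(Y)\to\widetilde K^*_{S^1}(S^F)$ has the form $u^I\Lambda\theta_F$ for a unique $I\in\bN\cup\{\infty\}$, where $u^\infty=0$. We call $\ind(Y)=I$ the \emph{Tate index} of $Y$.
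\end{defn}

\begin{note}
Suppose $Y$ is obtained from $S^F$ by attaching finitely many cells with finite isotropy. Each such cell is killed by inverting $u$, so $Y$ and $S^F$ have the same Tate cohomology $\Lambda[u^{-1}]\theta_F$, as in \cite[\S2.3]{CK}. The index records the lattice defined by $Y$ in this module. Mod $p$ ordinary cohomology would not serve here, because it has $[p](u)=0$.
\end{note}

\begin{lem}\label{lem:index}
\begin{enumerate}
\item If $Y\to Y'$ is a pointed equivariant map under $S^F$, then $\ind(Y)\le\ind(Y')$. Equality holds if the map is an isomorphism on integral homology.
\item If $W^{S^1}=0$, then $\ind(S^{F\oplus W})=\nu(W)$.
\end{enumerate}
\end{lem}
\begin{proof}
The restriction from $Y'$ factors through $Y$, which gives the inequality. A homology isomorphism is a stable equivalence, hence an equivalence in $\Sp^{BS^1}$. For (2), the generator $\theta_{F\oplus W}$ restricts to $e(W)\theta_F$.
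\end{proof}

\subsubsection{Unions of coordinate subspaces}
The following spaces will model action sublevel sets.

\begin{prop}\label{prop:arrangement}
Let $P\subset\{0,\dots,M\}^n$ be nonempty, and let $Y_P=\bigcup_{v\in P}F\oplus V_v\subset F\oplus V_{(M,\dots,M)}$. Then $\ind(Y_P^+)=\max_{v\in P}\nu(v)$.
\end{prop}
\begin{proof}
Let $I$ be the maximum. Lemma \ref{lem:index} gives $\ind(Y_P^+)\ge I$. For the converse we must extend $u^I\theta_F$ over $Y_P^+$. Since we can multiply by $\theta_F$, it suffices to treat $F=0$. The plan is to trade each $\bC(k)$ for $\nu(k)$ copies of $\bC(1)$, and then count dimensions.

Let $J=\{1,\dots,n\}\times\{1,\dots,M\}$. Let $\mathcal S$ be the poset of those subsets of $J$ which are contained in $\{(i,k):k\le v_i\}$ for some $v\in P$. Given morphisms $f_j:A_j\to B_j$ in $\Sp^{BS^1}$, for $j\in J$, put
\[
Z(f)=\colim_{\sigma\in\mathcal S}\ \bigotimes_{j\in\sigma}B_j\otimes\bigotimes_{j\notin\sigma}A_j .
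\]
This is functorial in the arrows $f_j$, and the term $\sigma=\emptyset$ gives a natural map $\bigotimes A_j\to Z(f)$.

Suppose each $f_j$ is the inclusion $S^0\to S^{U_j}$ for a representation $U_j$. Then $Z(f)$ is the suspension spectrum of $\big(\bigcup_{\sigma\in\mathcal S}\bigoplus_{j\in\sigma}U_j\big)^+$. Indeed, the spheres in this union are subcomplexes and are closed under intersection, so the union is their homotopy colimit. For $j=(i,k)$, put $U_j=\bC(k)$ and $U'_j=\bC(1)^{\oplus\nu(k)}$. The $U_j$ give the union $Y_P$. Let $Y'$ be the union given by the $U_j'$.

We claim that for each $j=(i,k)$ there is a homotopy commutative square in $\Sp^{BS^1}$
\[
\begin{array}{ccc}
S^0&\longrightarrow&S^{U_j}\\
\downarrow&&\downarrow\\
K&\longrightarrow&K\otimes S^{U'_j}
\end{array}
\]
whose left arrow is the unit and whose horizontal arrows are induced by the inclusions. The Thom class gives an equivalence $K\otimes S^{U_j'}\simeq\Sigma^{2\nu(k)}K$, under which the composite through $K$ becomes $u^{\nu(k)}$. So we may take for the right arrow the class $\big(u^{\nu(k)}/[k](u)\big)\theta_{U_j}$, which restricts to $u^{\nu(k)}$. This proves the claim.

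Choose a homotopy in each square. Applying $Z$, and then multiplying the copies of $K$ in any fixed order, we obtain
\begin{equation}\label{eq:trade}
\Sigma^\infty Y_P^+\longrightarrow K^{\otimes J}\otimes (Y')^+\longrightarrow K\otimes(Y')^+ .
\end{equation}
On $S^0$ this is the unit tensored with the inclusion $S^0\to(Y')^+$.

Now $Y'$ is a finite union of complex subspaces of dimension at most $I$ in a sum of copies of $\bC(1)$. A generic complex linear map from this sum to $\bC(1)^{\oplus I}$ is injective on each of these subspaces. It is equivariant, and its restriction to $Y'$ is proper. Pulling back the Thom class gives a map $(Y')^+\to\Sigma^{2I}K$ which restricts to $u^I$ on $S^0$. Composing with \eqref{eq:trade} and the multiplication of $K$ gives the required class on $Y_P^+$.
\end{proof}

\section{Circle-equivariant minimax capacities}

\subsection{Conventions}
Let $\cL=H^{1/2}(\bR/\bZ,\bC^n)$. We write $z(t)=\sum_k e^{2\pi\ii kt}z_k$, use the norm $\|z\|^2=|z_0|^2+2\pi\sum|k||z_k|^2$, and denote the $i$th coordinate of $z_k$ by $z_{i,k}$. Loop rotation acts on $z_k$ with weight $k$. The symplectic area is
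\[
Q(z)=\pi\sum_k k|z_k|^2 .
\]
Let $\cL_M\subset\cL$ be spanned by the modes with $|k|\le M$, and let $F_M\subset\cL_M$ be spanned by those with $-M\le k\le0$. We identify $V_v$ with the span of the modes $(i,k)$ with $1\le k\le v_i$.

Let $\cH$ be the set of smooth functions $H:\bC^n\to[0,\infty)$ which equal $\kappa\pi|z|^2$ outside a compact set, for some $\kappa\in\bR_{>0}\setminus\bZ$. The critical points of
\[
\Phi_H(z)=Q(z)-\int_0^1H(z(t))\,dt
\]
are the $1$-periodic solutions of $\dot z=\ii\nabla H(z)$. Let $\Spec(H)$ be the set of critical values. We quote two standard facts.

\begin{enumerate}
\item[(F1)] The set $\Spec(H)$ is nowhere dense. This is proved for compactly supported Hamiltonians in \cite[\S5.2]{HZ}. It applies here because all $1$-periodic orbits of $H$ lie in a ball, outside of which we may modify $H$ to be eventually constant.
\item[(F2)] A symplectic embedding of a bounded star-shaped open subset of $\bC^n$ into $\bC^n$ agrees, on any given compact subset, with a compactly supported Hamiltonian diffeomorphism \cite{EH1}, \cite[App.\ A]{Sch}.
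\end{enumerate}

\subsection{Minimax values}
We will need some functionals which do not come from Hamiltonians. Call $\Phi:\cL\to\bR$ \emph{admissible} if $\Phi\le Q$ and
\[
\Phi(z)=Q(z)-\kappa\pi\|z\|_{L^2}^2-b(z),\qquad\kappa\in\bR_{>0}\setminus\bZ .
\]
Here $b$ is required to be a bounded, rotation invariant $C^1$ function on $L^2$, with bounded gradient, which is smooth on each $\cL_M$. The functional $\Phi_H$ is admissible for all $H\in\cH$.

Let $W$ be a representation with $W^{S^1}=0$. Let $\Gamma_M(W)$ be the set of continuous, proper, equivariant maps $\psi:F_M\oplus W\to\cL_M$ which restrict to the inclusion on $F_M$. Define
\[
c^M_W(\Phi)=\inf\{t>0:\Phi\circ\psi\le t\text{ for some }\psi\in\Gamma_M(W)\},\qquad c_W(\Phi)=\limsup_{M\to\infty}c^M_W(\Phi).
\]
These numbers lie in $[0,\infty]$. It is immediate that
\begin{equation}\label{eq:lipschitz}
\Phi\le\Phi'+\epsilon\quad\Longrightarrow\quad c_W(\Phi)\le c_W(\Phi')+\epsilon\qquad(\epsilon\geq0).
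\end{equation}

\begin{lem}\label{lem:critical}
If $\Phi$ is admissible and $0<c_W(\Phi)<\infty$, then $c_W(\Phi)$ is a critical value of $\Phi$.
\end{lem}
\begin{proof}
Put $c=c_W(\Phi)$, and let $0<\epsilon<c/2$. Take any $M$ with $|c^M_W(\Phi)-c|<\epsilon/2$; there are arbitrarily large such $M$. We claim that $f=\Phi|_{\cL_M}$ satisfies $\|\nabla f\|<\epsilon$ at some point where $|f-c|\le\epsilon$.

Suppose not. Choose a smooth $\chi:\bR\to[0,1]$ which is supported in $(c-\epsilon,c+\epsilon)$ and equals $1$ on $[c-\epsilon/2,c+\epsilon/2]$. The vector field $-\chi(f)\nabla f/\|\nabla f\|^2$ is smooth, bounded and equivariant. It vanishes on $F_M$, because $f\le Q\le0$ there. Its time $\epsilon$ flow is therefore a homeomorphism which acts on $\Gamma_M(W)$ by composition, and it sends $\{f\le c+\epsilon/2\}$ into $\{f\le c-\epsilon/2\}$. This gives $c_W^M(\Phi)\le c-\epsilon/2$, a contradiction.

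We thus find $M_r\to\infty$ and $z^r\in\cL_{M_r}$ with $\Phi(z^r)\to c$ and $\Pi_r\nabla\Phi(z^r)\to0$, where $\Pi_r$ is the orthogonal projection to $\cL_{M_r}$. We have
\[
\nabla\Phi(z)=Tz-\iota^*\nabla b(z).
\]
Here $\iota:\cL\to L^2$ is the compact inclusion, and $T$ acts on the $k$th mode by $(k-\kappa)/|k|$ for $k\ne0$ and by $-2\pi\kappa$ for $k=0$. As $\kappa\notin\bZ$, the operator $T$ is invertible, and it commutes with $\Pi_r$. Since $\nabla b$ is bounded, $\iota^*\nabla b(z^r)$ converges along a subsequence. Along this subsequence $Tz^r$ converges, hence so does $z^r$. The limit is a critical point of value $c$.
\end{proof}

\begin{lem}\label{lem:constant}
Let $\Phi_s$, $s\in[0,1]$, be admissible functionals such that $\Phi_s-\Phi_0$ is bounded and depends continuously on $s$ in the supremum norm. Suppose there is an $H\in\cH$ such that the critical values of every $\Phi_s$ lie in $\Spec(H)$. Then $c_W(\Phi_s)$ is independent of $s$.
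\end{lem}
\begin{proof}
By \eqref{eq:lipschitz}, $c_W(\Phi_s)$ is either always infinite, or finite and continuous in $s$. In the second case it lies in $\{0\}\cup\Spec(H)$ by Lemma \ref{lem:critical}. This set contains no interval by (F1).
\end{proof}

\subsection{The capacities}

\begin{defn}
For a bounded set $U\subset\bC^n$ and $j\ge1$, put
\[
c_W(U)=\inf\{c_W(\Phi_H):H\in\cH,\ H|_U=0\},\qquad c_j^{p,m}(U)=\inf\{c_W(U):\nu(W)\ge j\}.
\]
\end{defn}

These numbers are monotone under inclusion. Replacing $H(z)$ by $r^2H(z/r)$ shows that they are multiplied by $r^2$ when $U$ is dilated by $r$.

\begin{lem}\label{lem:capacity}
\begin{enumerate}
\item If $\phi$ is a compactly supported Hamiltonian diffeomorphism, then $c_W(\phi(U))=c_W(U)$.
\item If $x\in\bN^n$, $t>0$, and $\langle x,\mu\rangle\le t$ on $U$, then $c_{V_x}(U)\le t$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\phi_s$ be a compactly supported Hamiltonian isotopy from the identity to $\phi$, and let $H\in\cH$. Then $H\circ\phi_s\in\cH$ and $\Spec(H\circ\phi_s)=\Spec(H)$. By Lemma \ref{lem:constant}, $c_W(\Phi_{H\circ\phi})=c_W(\Phi_H)$. It remains to note that $H$ vanishes on $\phi(U)$ exactly when $H\circ\phi$ vanishes on $U$.

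(2) Let $\epsilon>0$. Choose a smooth $\chi:\bC^n\to[0,1]$ which vanishes on $U$, and equals $1$ both outside a compact set and on $\{\langle x,\mu\rangle\ge t+\epsilon\}$. Choose a non-integer $\kappa>\max x_i$. Then $H=\kappa\pi|z|^2\chi$ lies in $\cH$, vanishes on $U$, and satisfies $H\ge\langle x,\mu\rangle-t-\epsilon$ everywhere. For $M\ge\max x_i$, the inclusion of $F_M\oplus V_x$ lies in $\Gamma_M(V_x)$. On its image,
\[
\Phi_H(z)\le\pi\sum_{i,k}(k-x_i)|z_{i,k}|^2+t+\epsilon\le t+\epsilon.\qedhere
\]
\end{proof}

\section{The capacities of convex toric domains}

\subsection{The main theorem and its applications}
The remainder of the paper is devoted to the following theorem and its consequences.

\begin{thm}\label{thm:formula}
For every moment region $\Omega\subset\bR^n_{\ge0}$,
\[
c_j^{p,m}(X_\Omega)=\min\{h_\Omega(v): v\in\bN^n,\ \nu(v)\ge j\}.
\]
\end{thm}

We derive the applications first. The function $h_\Omega$ is convex, homogeneous, proper and nondecreasing in each variable. Moreover, $\Omega\subset\Omega'$ if and only if $h_\Omega\le h_{\Omega'}$. For the ellipsoid $E(a_1,\dots,a_n)$ we have $h(x)=\max a_ix_i$, and $X_\Omega$ is contained in this ellipsoid if and only if $h_\Omega(1/a_1,\dots,1/a_n)\le1$.

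\begin{cor}\label{cor:obstruction}
Let $\Omega,\Omega'\subset\bR^n_{\ge0}$ be moment regions, and suppose that $X^d_\Omega\times\bC^N$ embeds symplectically into $X^d_{\Omega'}\times\bC^N$. Then for every odd prime $p$, every $m\ge1$ and every nonzero $x\in\bN^n$, there is a $v\in\bN^n$ with
\[
\nu(v)\ge\nu(x)\qquad\text{and}\qquad h_\Omega(v)\le h_{\Omega'}(x).
\]
\end{cor}
\begin{proof}
First let $d=1$, and put $t=h_{\Omega'}(x)$. For $r<1$ and $S>t$, let $\Omega_1=r\Omega\times[0,S]^N$. By (F2), the embedding agrees on $X_{\Omega_1}$ with a compactly supported Hamiltonian diffeomorphism. The image of $X_{\Omega_1}$ is bounded, and $\langle(x,0),\mu\rangle\le t$ on it. Lemma \ref{lem:capacity} gives $c^{p,m}_{\nu(x)}(X_{\Omega_1})\le t$.

By Theorem \ref{thm:formula}, there is $(v,w)\in\bN^n\times\bN^N$ with $\nu(v)+\nu(w)\ge\nu(x)$ and $rh_\Omega(v)+S|w|\le t$. As $S>t$, we have $w=0$. Hence $r\min\{h_\Omega(v):\nu(v)\ge\nu(x)\}\le t$, and we let $r\to1$.

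For general $d$, the domain $X^d_\Omega$ is itself a convex toric domain in $\bC^{nd}$. Its support function sends $\tilde v\in\bN^{nd}$ to $h_\Omega(v)$, where $v_i$ is the largest entry of the $i$th block of $\tilde v$. Also $\nu(\tilde v)\le d\,\nu(v)$. Apply the case $d=1$ to the vector $\tilde x$ obtained by repeating each $x_i$ exactly $d$ times, for which $\nu(\tilde x)=d\,\nu(x)$.
\end{proof}

\begin{thm}\label{thm:ellipsoid}
Let $\Omega\subset\bR^n_{\ge0}$ be a symmetric moment region, and let $d\ge1$, $N\ge0$. Let $E=E^d(a,\dots,a,b,\dots,b)$, where $a\le b$ and $b$ occurs $\ell$ times, $1\le\ell<n$. Assume that $\ell\le2$, or that $1-1/\ell\le q(1-a/b)\le1$ for some integer $q\geq1$. Then $X^d_\Omega\times\bC^N$ embeds symplectically into $E\times\bC^N$ if and only if $X^d_\Omega\subset E$.
\end{thm}
\begin{proof}
Suppose the embedding exists, and write $h=h_\Omega$. If $a=b$ then $\ell\le 2$, and this case follows from the case $a<b$ by letting $b$ decrease to $a$. So assume $a<b$. If $\ell\le2$, then $q=\lfloor(1-a/b)^{-1}\rfloor$ satisfies $1/2\le q(1-a/b)\le1$. Thus in all cases we have an integer $q\geq1$ with
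\[
qa/b=q-1+s,\qquad 0\le s\le1/\ell,\qquad s<1 .
\]

Take $m=2$ and a prime $p>nq$, and put $j=\lfloor sp\rfloor$. Then $j<p$ and $\ell j\le p$. Let $x\in\bN^n$ have its first $n-\ell$ entries equal to $qp$, and its last $\ell$ entries equal to $(q-1)p+j$. The support function of the ellipsoid takes the value $qpa$ at $x$. By Corollary \ref{cor:obstruction}, there is a $v$ with $\nu(v)\ge\nu(x)$ and $h(v)\le qpa$. We claim that
\begin{equation}\label{eq:claim}
h(x)\le h(v).
\end{equation}
Granting this, $h(x/qpa)\le1$. Letting $p\to\infty$ gives $h(1/a,\dots,1/a,1/b,\dots,1/b)\le1$, which is the desired inclusion.

We now prove \eqref{eq:claim}. Averaging over permutations shows that $h(v)\ge\frac{|v|}{n}h(1,\dots,1)$. If $|v|\ge nqp$, this gives $h(v)\ge h(qp,\dots,qp)\ge h(x)$. So assume $|v|<nqp$, whence $|v|<p^2-1$. Then \eqref{eq:twoscale} applies to $v$ and $x$, and $\nu(v)\geq\nu(x)$ leaves two possibilities:
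\begin{enumerate}
\item[(i)] $\delta(v)=\delta(x)=nq-\ell$ and $|v|\ge|x|$;
\item[(ii)] $\delta(v)\ge nq-\ell+1$.
\end{enumerate}

Arrange $v$ in nonincreasing order, and let $S_v(r)=v_1+\dots+v_r$. It suffices to show that $S_v(r)\ge S_x(r)$ for all $r$. Indeed, by symmetry $h(x)=\langle x,y\rangle$ for some $y\in\Omega$ with $y_1\ge\dots\ge y_n\ge0$, and summation by parts then gives $\langle x,y\rangle\le\langle v,y\rangle\le h(v)$.

If $\delta(v)\ge nq-\ell'$, then
\begin{equation}\label{eq:partial}
S_v(r)\ge p\min\{qr,\ (q-1)r+n-\ell'\}.
\end{equation}
To see this, note that either $\lfloor v_i/p\rfloor\ge q$ for all $i\le r$, or $\lfloor v_i/p\rfloor\le q-1$ for all $i>r$. These two cases give the two terms of the minimum.

Taking $\ell'=\ell$ in \eqref{eq:partial}, we get $S_v(r)\ge pqr=S_x(r)$ for $r\le n-\ell$. In case (i), the inequality also holds at $r=n$. It then holds in between, since $S_v$ is concave and $S_x$ is affine on $[n-\ell,n]$. In case (ii), take $\ell'=\ell-1$. For $r>n-\ell$ we obtain
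\[
S_v(r)\ge p\big((q-1)r+n-\ell\big)+p\ \ge\ p\big((q-1)r+n-\ell\big)+\ell j\ \ge\ S_x(r).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:rigid}
Let $\Omega,\Omega'\subset\bR^2_{\ge0}$ be moment regions, with $\Omega$ symmetric, and let $d\geq1$, $N\ge0$. Then $X^d_\Omega\times\bC^N$ embeds symplectically into $X^d_{\Omega'}\times\bC^N$ if and only if $\Omega\subset\Omega'$.
\end{thm}
\begin{proof}
Suppose the embedding exists. For $x\in\bR^2_{>0}$ with $h_{\Omega'}(x)=1$, the domain $X^d_{\Omega'}$ lies in $E^d(1/x_1,1/x_2)$. Theorem \ref{thm:ellipsoid} with $n=2$ and $\ell=1$ gives $h_\Omega(x)\le1$; the order of the two axes is immaterial because $\Omega$ is symmetric. By homogeneity and continuity, $h_\Omega\le h_{\Omega'}$.
\end{proof}

For two domains $X,X'$, consider the coarse symplectic Banach--Mazur distance. We normalize it as the infimum of $\log\lambda$ over those $\lambda\ge1$ for which $X$ embeds into $\sqrt\lambda X'$ and $X'$ embeds into $\sqrt\lambda X$. Applying Theorem \ref{thm:rigid} in both directions gives:

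\begin{cor}\label{cor:BM}
For symmetric moment regions $\Omega,\Omega'\subset\bR^2_{\ge0}$, the distance between $X_\Omega^d\times\bC^N$ and $X_{\Omega'}^d\times\bC^N$ is $\max_{x\ne0}|\log(h_\Omega(x)/h_{\Omega'}(x))|$. In particular, these domains are symplectomorphic only if $\Omega=\Omega'$.
\end{cor}

When the target is an ellipsoid, symmetry can be weakened to a condition at one point.

\begin{prop}\label{prop:balanced}
Let $\Omega\subset\bR^2_{\geq0}$ be a moment region on which $y_1+y_2$ attains its maximum at a point $(s,s)$. Then $X^d_\Omega\times\bC^N$ embeds symplectically into $E^d(a,b)\times\bC^N$ if and only if $X^d_\Omega$ is contained in $E^d(a,b)$ or in $E^d(b,a)$.
\end{prop}
\begin{proof}
Write $h=h_\Omega$, so that $h(v)\ge s|v|$ with equality on the diagonal. Suppose that $a\le b$ and that the embedding exists. Take $m=2$ and $x=(p,j)$ with $j=\lceil pa/b\rceil-1$. Corollary \ref{cor:obstruction} gives $v$ with $\nu(v)\ge\nu(x)$ and $h(v)\le pa$. It suffices to prove that $h(v)\ge\min\{h(p,j),h(j,p)\}$, and then let $p\to\infty$.

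If $|v|\ge2p$, then $h(v)\ge h(p,p)$ and we are done. Otherwise, \eqref{eq:twoscale} forces $\delta(v)=1$ and $|v|\ge p+j$. Say $v_1\ge p$. The point $(p,|v|-p)$ lies on the segment from $v$ to $(|v|/2,|v|/2)$, and $h(|v|/2,|v|/2)\le h(v)$. By monotonicity and convexity, $h(p,j)\le h(p,|v|-p)\le h(v)$. The case $v_2\ge p$ is the same.
\end{proof}

\begin{exmp}\label{ex:three}
Let $\Omega=\{y\in[0,1]^2:y_1+y_2\le3/2\}$, so that $h_\Omega(x)=\max(x_1,x_2)+\frac12\min(x_1,x_2)$. By Theorem \ref{thm:rigid}, $X_\Omega\times\bC^N$ embeds into $E(c,3c)\times\bC^N$ exactly when $c\ge7/6$.

The Gutt--Hutchings capacities of $X_\Omega$ begin $1,\frac32,\frac52,3$, and those of $E(1,3)$ begin $1,2,3,3$. In both sequences, adding $4$ to the index adds $3$ to the value. So these capacities only give $c\ge1$.

The discrepancy is already visible for $x=(3,1)$. Rationally, $v=(2,2)$ has the same index as $x$, and $h_\Omega(2,2)=3$. At $p=3$ this vector is excluded, because $\nu(2,2)=4<3^m+3=\nu(3,1)$. The least admissible value is then $h_\Omega(3,1)=7/2$, and $7/2\le3c$ is the sharp bound.
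\end{exmp}

\subsection{The strategy for the proof of Theorem \ref{thm:formula}}\label{subsec:strategy}
The upper bound is a consequence of Lemma \ref{lem:capacity}. For the lower bound, we replace a toric Hamiltonian by a function of the time average
\[
\bar\mu(z)=\int_0^1\mu(z(t))\,dt,\qquad \bar\mu_i(z)=\pi\sum_k|z_{i,k}|^2 .
\]
This does not change the minimax values, and it makes the functional explicit in Fourier coordinates. For a moment region $\Omega_0$ and $t>0$, let
\[
D_M(\Omega_0,t)=\{z\in\cL_M:\bar\mu(z)\in\Omega_0^\circ,\ Q(z)>t\}.
\]
This is a bounded, open, invariant set which is disjoint from $F_M$. We will establish the following two statements.

\begin{enumerate}
\item If $\Omega_0\subset\Omega^\circ$ and $t>c_W(X_\Omega)$, then for some $M$ there is a $\psi\in\Gamma_M(W)$ whose image avoids $D_M(\Omega_0,t)$.
\item If $\Omega_0$ is a polytope, then the Tate index of $\cL_M^+\setminus D_M(\Omega_0,t)$, as a space under $S^{F_M}$, equals $\max\{\nu(v):v\in\{0,\dots,M\}^n,\ h_{\Omega_0}(v)\le t\}$.
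\end{enumerate}

Statement (1) is proved in Section \ref{sec:average}, and statement (2) in Section \ref{sec:sublevel}.

\begin{proof}[Proof of Theorem \ref{thm:formula}, given (1) and (2)]
Let $c$ be the minimum in the statement. For every nonzero $v$ we have $\langle v,\mu\rangle\le h_\Omega(v)$ on $X_\Omega$. Thus $c_{V_v}(X_\Omega)\le h_\Omega(v)$ by Lemma \ref{lem:capacity}, and so $c^{p,m}_j(X_\Omega)\le c$.

Conversely, let $\nu(W)\ge j$ and $t>c_W(X_\Omega)$. Given $0<\epsilon<1$, choose a moment region $\Omega_0$ which is a polytope, with $(1-\epsilon)\Omega\subset\Omega_0\subset\Omega^\circ$. For instance, cover $(1-\epsilon)\Omega$ by finitely many boxes $\prod[0,y_i]$ with $y\in\Omega^\circ$, and take their convex hull.

The map $\psi$ given by (1) is proper. It therefore extends to a map
\[
S^{F_M\oplus W}\to\cL_M^+\setminus D_M(\Omega_0,t)
\]
under $S^{F_M}$. By Lemma \ref{lem:index} and (2), there is a $v$ with $\nu(v)\ge\nu(W)\ge j$ and $h_{\Omega_0}(v)\le t$. Hence $(1-\epsilon)c\le(1-\epsilon)h_\Omega(v)\le t$. Letting $\epsilon\to0$ and $t\to c_W(X_\Omega)$ gives $c\le c_W(X_\Omega)$.
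\end{proof}

\section{Averaging the action functional}\label{sec:average}

In this section we prove statement (1) of Section \ref{subsec:strategy}.

Choose $H\in\cH$ which vanishes on $X_\Omega$ and satisfies $c_W(\Phi_H)<t$. Since $X_\Omega$ is a neighborhood of the origin, there is a non-integer $\kappa>0$ with $H\le\kappa\pi|z|^2$ everywhere. Choose a smooth $\chi:\bR^n\to[0,1]$ which vanishes on $\Omega_0$ and equals $1$ on $\bR^n_{\ge0}\setminus\Omega^\circ$. Put
\[
g(y)=\kappa\,\chi(y)\sum_iy_i,\qquad G=g\circ\mu .
\]
Then $G\in\cH$ and $G\ge H$. Thus $c_W(\Phi_G)<t$ by \eqref{eq:lipschitz}. Define the averaged functional
\[
\Psi(z)=Q(z)-g(\bar\mu(z)).
\]

\begin{lem}\label{lem:average}
The functional $\Psi$ is admissible, and $c_W(\Psi)=c_W(\Phi_G)$.
\end{lem}
\begin{proof}
We have $\sum_i\bar\mu_i(z)=\pi\|z\|^2_{L^2}$. Hence $\Psi=Q-\kappa\pi\|z\|_{L^2}^2-g_0\circ\bar\mu$, where $g_0(y)=g(y)-\kappa\sum y_i$ vanishes outside a bounded part of the orthant. Also $g\ge0$ on the orthant. So $\Psi$ is admissible, with the same $\kappa$ as $\Phi_G$. It follows that the functionals $\Phi_s=(1-s)\Phi_G+s\Psi$ are admissible, and that $\Psi-\Phi_G$ is bounded.

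A loop is a critical point of $\Phi_s$ if and only if each of its coordinates $z^{(i)}$ is a weak solution of
\begin{equation}\label{eq:crit}
\dot z^{(i)}(\tau)=2\pi\ii\,\rho_i(\tau)\,z^{(i)}(\tau),\qquad \rho_i(\tau)=(1-s)\,\partial_ig\big(\mu(z(\tau))\big)+s\,\partial_ig\big(\bar\mu(z)\big).
\end{equation}
The functions $\rho_i$ are real and bounded. A solution therefore lies in $H^1$, and each $|z^{(i)}|$ is constant. Thus $\mu(z(\tau))=\bar\mu(z)$ for all $\tau$. On loops with this property, neither \eqref{eq:crit} nor the value of $\Phi_s$ depends on $s$. So every $\Phi_s$ has $\Spec(G)$ as its set of critical values, and Lemma \ref{lem:constant} applies.
\end{proof}

By Lemma \ref{lem:average}, $c_W(\Psi)<t$. Hence for large $M$ there is a $\psi\in\Gamma_M(W)$ with $\Psi\circ\psi\le t$. On $D_M(\Omega_0,t)$ we have $g\circ\bar\mu=0$, so that $\Psi=Q>t$. The image of $\psi$ therefore avoids $D_M(\Omega_0,t)$, which proves (1). \qed

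\section{Sublevel set computation}\label{sec:sublevel}

In this section we prove statement (2) of Section \ref{subsec:strategy}. Write $h=h_{\Omega_0}$ and $D=D_M(\Omega_0,t)$, and put
\[
P=\{v\in\{0,\dots,M\}^n:h(v)\le t\},\qquad Y=\bigcup_{v\in P}F_M\oplus V_v\subset\cL_M .
\]

\begin{lem}\label{lem:retract}
The set $D$ is contained in $\cL_M\setminus Y$, and the inclusion is a homotopy equivalence.
\end{lem}
\begin{proof}
Let $J=\{(i,k):1\le i\le n,\ |k|\le M\}$. To $z\in\cL_M$ we associate $r\in\bR^J_{\ge0}$, where $r_{i,k}=\pi|z_{i,k}|^2$. Both $Q$ and $\bar\mu$ are linear functions of $r$. Hence $D$ is the preimage of a \emph{convex} set $D_0\subset\bR^J_{\ge0}$.

For $\sigma\subset J$, define $v(\sigma)\in\bN^n$ by $v(\sigma)_i=\max(\{0\}\cup\{k:(i,k)\in\sigma\})$. Call $\sigma$ \emph{large} if $h(v(\sigma))>t$. Since $h$ is monotone, $z\notin Y$ if and only if $\supp r$ is large. If $r\in D_0$, then
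\[
t<Q\le\langle v(\supp r),\bar\mu\rangle\le h(v(\supp r)).
\]
So $\supp r$ is large, which proves that $D\subset\cL_M\setminus Y$.

Conversely, let $\sigma$ be large, and choose $y\in\Omega_0^\circ$ with $\langle v(\sigma),y\rangle>t$. As $\Omega_0^\circ$ is downward closed, we may assume that $y_i=0$ whenever $v(\sigma)_i=0$. Let $b_\sigma\in\bR^J_{\geq0}$ have entry $y_i$ in position $(i,v(\sigma)_i)$ for each $i$, and zeros elsewhere. Then $b_\sigma\in D_0$ and $\supp b_\sigma\subset\sigma$.

For $r$ with large support, define
\[
\beta(r)=\frac{\sum_{\sigma\text{ large}}r^\sigma\,b_\sigma}{\sum_{\sigma\text{ large}}r^\sigma},\qquad\text{where }\ r^\sigma=\prod_{j\in\sigma}r_j .
\]
The denominator is positive because of the term $\sigma=\supp r$. So $\beta$ is continuous, $\beta(r)\in D_0$, and $\supp\beta(r)\subset\supp r$. The path $r(s)=(1-s)r+s\beta(r)$ has large support for every $s\in[0,1]$, and it stays in $D_0$ if $r\in D_0$.

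Lift this path to $\cL_M$ by putting $z_j(s)=z_j\sqrt{r_j(s)/r_j}$ if $z_j\ne0$, and $z_j(s)=0$ otherwise. The lift is continuous in $(z,s)$, because $r_j(s)$ is continuous and vanishes when $z_j=0$. It is a homotopy of $\cL_M\setminus Y$ which starts at the identity, preserves $D$, and ends with image in $D$. The lemma follows.
\end{proof}

We can now finish the proof. Let $Z=\cL_M^+\setminus D$, a compact subset of the sphere $\cL_M^+$ which contains $Y^+$. As $\Omega_0$ is a polytope, $Z$ and $Y^+$ are semialgebraic, so $(Z,Y^+)$ is a triangulable pair. Let $e=\dim_\bR\cL_M$. Alexander duality \cite[Thm.\ 6.2.17]{Spa} and Lemma \ref{lem:retract} give
\[
H^q(Z,Y^+;\bZ)\cong H_{e-q}(\cL_M\setminus Y,\,D;\bZ)=0\qquad\text{for all }q .
\]
Hence the inclusion $Y^+\to Z$, which is an equivariant map under $S^{F_M}$, is an isomorphism on integral homology. By Lemma \ref{lem:index} and Proposition \ref{prop:arrangement},
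\[
\ind(Z)=\ind(Y^+)=\max_{v\in P}\nu(v).
\]
This proves (2), and completes the proof of Theorem \ref{thm:formula}. \qed

\end{document}
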